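\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{disclaimer}[thm]{Disclaimer}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\pa}{\mathsf{a}}
\newcommand{\pb}{\mathsf{b}}
\newcommand{\pc}{\mathsf{c}}
\newcommand{\sT}{\mathsf{T}}

\title{Non-fillable contact manifolds without algebraic torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every odd dimension at least $17$ we construct infinitely many closed contact manifolds which have no weak symplectic filling, although their Symplectic Field Theory has an augmentation. Hence the algebraic torsion of Latschev and Wendl is not a complete obstruction to fillability. Our obstruction is a Chern number carried by a positive-dimensional moduli space of holomorphic curves, and for every $k$ there are examples with no curves of index $1,\dots,k$ without negative ends. This answers questions of Zhou. The proofs do not use the analytic foundations of SFT.
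\end{abstract}

\tableofcontents

\section{Introduction}

Latschev and Wendl \cite{LW} used Symplectic Field Theory (SFT) to attach to a contact manifold an order of \emph{algebraic torsion}, which is infinite if the manifold is strongly fillable. Moreno \cite{Mo1,Mo2} carried this invariant into higher dimensions. He showed that it detects the Giroux torsion of \cite{MNW}, and he found tight $5$-manifolds which have no Giroux torsion and are non-fillable because their algebraic torsion is finite. The question behind this line of work is whether algebraic torsion accounts for \emph{all} non-fillability.

The evidence so far has been that it does. Moreno and Zhou \cite{MZ} defined a genus zero version, algebraic planar torsion. Zhou \cite{Zh} has recently realized every finite order in every dimension at least $5$. He also checked that all the non-fillable contact manifolds then known in these dimensions, including the exotic spheres of \cite{BGMZ}, have finite algebraic planar torsion with suitable coefficients. He then asked \cite[Question 1.1]{Zh} whether there are filling obstructions beyond the non-existence of an SFT augmentation, and whether there are obstructions coming from moduli spaces of higher dimension. We show that the answer to both questions is yes.

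There are two tasks, and they pull in opposite directions. To exclude torsion of every order one has to control curves of every genus with any number of punctures. To exclude fillings one needs some curves to be present. We deal with the first task through the Reeb dynamics alone. We start from a circle bundle over a projective variety with very ample canonical class, where all Conley--Zehnder indices are very negative. We then perform contact $(+1)$-surgery on two Legendrian spheres which are clasped along a $d$-sphere. The surgery traps a single new orbit $\gamma_0$. After this, the only curves without negative ends which can have positive index are planes asymptotic to $\gamma_0$, and their index is $d\geq 3$. Algebraic torsion only counts curves of index $1$.

For the second task, we twist the clasp so that it carries a non-zero Chern number. A filling would provide disjoint Lagrangian discs bounded by the two Legendrians. From these we produce two Lagrangian spheres in a closed symplectic manifold which meet in three points, and whose Floer operator, deformed by a Chern class, violates the equation that its square must satisfy. The deformation is what allows a $(d-1)$-dimensional family of strips to contribute.

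\subparagraph*{On the invariant.} We follow the conventions of \cite{LW,Mo2}. Given a nondegenerate contact form, let $\mathcal A$ be the graded commutative algebra with one generator $q_\gamma$ for each good closed Reeb orbit. The operator $\mathbf D_{SFT}$ on $\mathcal A[[\hbar]]$ has one term for each moduli space of connected curves of index $1$ in the symplectization. This term differentiates in the variables of the positive ends and multiplies by those of the negative ends. The algebraic torsion $AT(M,\xi)$ is the least $k$ for which $\hbar^k$ is exact, or $\infty$ if there is none. There are twisted versions, with coefficients in group rings of quotients of $H_2(M)$; our examples have $H_2(M)=0$, so these all coincide.

Suppose that no curve without negative ends can have index $1$. Then the image of $\mathbf D_{SFT}$ lies in the ideal generated by the $q_\gamma$. Setting all $q_\gamma$ to zero therefore defines an augmentation $\mathcal A[[\hbar]]\to\R[[\hbar]]$, and $AT(M,\xi)=\infty$. This is the only fact about SFT that we need.

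\subparagraph*{Statement of results.}

\begin{thm}\label{main}
For every $n\geq 8$ there are infinitely many pairwise non-diffeomorphic closed $2$-connected contact manifolds $(M^{2n+1},\xi)$ which admit no weak symplectic filling, and whose SFT admits an augmentation. In particular, $AT(M,\xi)=\infty$.
\end{thm}

This is the case $d=3$ of the following result, in which SFT does not appear.

\begin{thm}\label{precise}
Let $d\equiv 3 \pmod 4$ be positive, and let $n\geq 2d+2$. There are infinitely many pairwise non-diffeomorphic closed $2$-connected contact manifolds $(M^{2n+1},\xi)$ with the following properties.
\begin{enumerate}
\item There is a nondegenerate contact form for $\xi$ with a simple closed orbit $\gamma_0$ such that $\mu_{CZ}(\gamma_0^k)=-k(n-d-2)$ for all $k\geq1$. Every other closed orbit has $\mu_{CZ}\leq -n$.
\item For this form, every connected punctured curve in $\R\times M$ without negative ends has index at most $0$, except for planes asymptotic to $\gamma_0$, which have index $d$.
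\item $(M,\xi)$ has no weak symplectic filling.
\end{enumerate}
\end{thm}

Since $d$ can be as large as we like, we obtain:

\begin{cor}
For every $k$ there is a closed contact manifold which is not weakly fillable, and which has a nondegenerate contact form admitting no curves without negative ends of index $1,\dots,k$.
\end{cor}

Part 2 of the theorem also applies to the invariants whose foundations are established. The contact homology algebra of \cite{Pa} has the zero augmentation, so it does not vanish. Since it vanishes for overtwisted manifolds \cite{BvK,CMP}, we get:

\begin{cor}
The manifolds of Theorem \ref{precise} are tight, have non-zero contact homology, and have infinite algebraic planar torsion in the sense of \cite{MZ}.
\end{cor}

We do not know whether Theorem \ref{main} holds in dimensions below $17$, or on spheres. Our method needs a non-zero higher Chern class, and it needs the iterates of $\gamma_0$ to have low index. We expect, but do not prove, that the planes asymptotic to $\gamma_0$ sweep out a cycle on which this Chern class is non-zero. If so, the obstruction is visible in the larger version of SFT in \cite{EGH}, where marked points are constrained by cohomology classes.

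Several ingredients come from earlier work. That a filling of a $(+1)$-surgery yields Lagrangian discs was exploited in \cite{CET}; see also \cite{ALZ}. That closed orbits after surgery come from words in Reeb chords goes back to \cite{BEE}. Avdek \cite{Av} developed this for $(+1)$-surgery in dimension $3$, where he obtained holomorphic planes from discs with only positive punctures. Strips with two positive punctures also appear in \cite{CDGG}. We find our Lagrangian spheres by complexifying a Morse function, in the spirit of \cite{Jo}; they are analogues of the plumbings along a circle in \cite{SW}. The confinement argument in Lemma \ref{family} is a version of the open mapping argument of Biran and Cornea \cite{BC}.

\begin{disclaimer}
The statement $AT=\infty$ presupposes a construction of SFT. By Theorem \ref{precise}(2), it holds for any construction whose differential counts curves of index $1$. The proof of Theorem \ref{precise} uses virtual techniques only through the Lagrangian Floer theory of Fukaya, Oh, Ohta and Ono \cite{FOOO}, in the form recalled in Theorem \ref{fooo}.
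\end{disclaimer}

\section*{Guide to the document}

The Lagrangian spheres are constructed in Section \ref{spheres}, and the contact manifolds in Section \ref{construction}. Sections \ref{trapped} and \ref{indices} describe the Reeb dynamics. Section \ref{nonfill} proves non-fillability and does not use these two sections. The pieces are put together in Section \ref{proofs}.

\paragraph*{Basic notions.} Let $(M^{2n+1},\xi=\ker\alpha)$ be closed and $2$-connected. A connected curve in $\R\times M$ of genus $g$, with positive ends $\gamma_1,\dots,\gamma_s$ and no negative ends, has index
\begin{equation}\label{index}
(n-2)(2-2g-s)+\sum_{i=1}^s\mu_{CZ}(\gamma_i).
\end{equation}

We identify $\xi$ with the quotient of $TM$ by the Reeb direction, and we use graded Lagrangians as in \cite{Se1}. Choose a compatible complex structure on $\xi$ and a trivialization of $\det_\C\xi$. A Lagrangian subspace $\ell\subset\xi_x$ then has a squared phase $\det^2(\ell)\in S^1$. A \emph{grading} of $\ell$ is a real number $\theta(\ell)$ with $e^{2\pi i\theta(\ell)}=\det^2(\ell)$, and $\ell[k]$ denotes $\ell$ with its grading raised by $k$. Over a simply connected base, different choices give isomorphic spaces of graded Lagrangians.

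If $\ell',\ell$ are transverse, there is a unitary frame in which $\ell'=\R^n$ and $\ell=\bigoplus_a e^{i\vartheta_a}\R$ with $0<\vartheta_a<\pi$. For graded $\ell',\ell$ put
\begin{equation}\label{iota}
\iota(\ell',\ell)=\theta(\ell)-\theta(\ell')-\frac1\pi\sum_a\vartheta_a .
\end{equation}
This is an integer. It is locally constant on transverse pairs and does not depend on the complex structure.

The linearized Reeb flow transports graded Lagrangians. For an orbit segment $\sigma$, let $\Delta(\sigma)$ be the largest increase of $\theta$ along $\sigma$, over all initial subspaces $\ell$. The increases for different $\ell$ differ by at most $2n$. The function $\Delta$ is continuous, and it is subadditive under concatenation. The \emph{mean index} of a closed orbit is
$$
\widehat\mu(\gamma)=\lim_{k\to\infty}\Delta(\gamma^k)/k\leq\Delta(\gamma).
$$
It depends continuously on the linearized flow, and it equals $k$ if the return map takes some $\ell$ to $\ell[k]$. For nondegenerate $\gamma$ one has $|\mu_{CZ}(\gamma)-\widehat\mu(\gamma)|\leq n$, and $\mu_{CZ}(\gamma)=\widehat\mu(\gamma)$ if $\gamma$ is hyperbolic; see \cite{SZ}.

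\begin{notation}
From now on $d=4j-1$ and $n\geq 2d+2$ are fixed, and $r=n-d$. We write $\mathbf c=c_{2j}$ for the Chern class of degree $d+1$.
\end{notation}

\section{Model contact manifolds}

\subsection{Two Lagrangian spheres in a projective variety}\label{spheres}

\begin{prop}\label{pair}
There is a compact symplectic $2n$-manifold $(U,\omega)$ with boundary, which is a regular neighbourhood of the union of two Lagrangian spheres $L_1,L_2$, with the following properties.
\begin{enumerate}
\item $L_1$ and $L_2$ intersect cleanly along a sphere $C\cong S^d$, whose normal bundle in $L_1$ is trivial.
\item The generator $A$ of $H_{d+1}(U)\cong H_d(C)$ satisfies $\langle\mathbf c(TU),A\rangle\neq0$.
\item For arbitrarily large $N$, the same $U$ embeds symplectically in a closed simply connected symplectic $2n$-manifold $(Z,\omega)$ such that $H_2(Z)=\Z$, the class $[\omega]$ generates $H^2(Z;\Z)$, and $c_1(Z)=-N[\omega]$. Moreover $|\chi(Z)|\to\infty$ as $N\to\infty$.
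\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: a real variety.} Let $\Gr$ be the Grassmannian of $a$-planes in $\C^{2a+1}$, with real locus $\Gr_\R$. By Bott periodicity, for large $a$ there is an embedded sphere $\Sigma\cong S^{d+1}$ in $\Gr_\R$ on which the tautological bundle $E$ has $p_j(E)\neq0$. Since $T\Gr_\R\oplus(E\otimes E)\cong E^{\oplus(2a+1)}$, and products of positive degree classes vanish on a sphere, we have $p_j(T\Gr_\R)=p_j(E)\neq0$ on $\Sigma$.

As $n-d\geq d+1$, the normal bundle of $\Sigma$ is the sum of a bundle of rank $n-d$ and a trivial one. Hence $\Sigma$ lies in a closed $(n+1)$-manifold $Q\subset\Gr_\R$ which is the regular zero set of a map to a Euclidean space. We have $\langle p_j(TQ),[\Sigma]\rangle\neq0$. Choose a smooth function $f$ on $Q$, with $2$ as a regular value, such that $\{f\leq2\}$ is a disc bundle around $\Sigma$ containing exactly two critical points, both nondegenerate. These are a minimum $p_0$ with value $0$, and a point $p_1$ of index $d+1$ with value $1$.

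Let $\sigma$ be the sum of the squares of the Pl\"ucker coordinates. It has no zeros on $\Gr_\R$. The quotients $s/\sigma^m$, where $m\geq1$ and $s$ is a real section of $\mathcal O(2m)$, are dense in $C^\infty(\Gr_\R)$, because they include all polynomials in the coordinates of a smooth embedding of $\Gr_\R$ into Euclidean space. Also, a Euclidean open set of real sections is Zariski dense among complex sections. After a $C^\infty$-small perturbation of $Q$, $\Sigma$ and $f$, which moves the two critical values slightly, we may therefore assume the following:
\begin{itemize}
\item $Q$ is the real locus of a smooth complete intersection $P\subset\Gr$ of complex dimension $n+1$, defined over $\R$;
\item $f=s_0/s_\infty$ for real sections $s_0,s_\infty$ of $\mathcal O(2m)$, with $s_\infty$ close to $\sigma^m$, which span a Lefschetz pencil on $P$ with distinct critical values.
\end{itemize}
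A non-real critical point with a real value would share this value with its conjugate. So $f(p_0)$ and $f(p_1)$ are the only critical values of the pencil in $[f(p_0),f(p_1)]$.

\textbf{Step 2: vanishing cycles.} Give $P$ the Fubini--Study form $\omega$, in the class $c_1(\mathcal O(1))$. Let $Z_0=\{s_0=s_\infty/2\}$ be the fiber over $1/2$. Let $L_1,L_2\subset Z_0$ be the vanishing cycles of $p_0,p_1$ along the real axis; see \cite[\S16]{Se2}. They are Lagrangian spheres. They avoid the base locus $Z_0\cap\{s_\infty=0\}$, because parallel transport fixes it.

Complex conjugation is anti-symplectic and commutes with parallel transport along the real axis. On $Q$, this transport is the normalized gradient flow of $f$. The real locus of $Z_0$ is the $n$-sphere $\{f=1/2\}\subset Q$. It flows into $p_0$, so it equals $L_1$. Thus $L_1\cap L_2$ is the fixed set of conjugation on $L_2$, and $TL_1\cap TL_2$ is the fixed part of $TL_2$. So the intersection is clean. It consists of the real points which flow into $p_1$, that is, it is the attaching sphere $C$ of the handle of $p_1$. This proves 1. Let $U$ be a regular neighbourhood of $L_1\cup L_2$ which misses the base locus. It is $2$-connected.

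The class $A$ is represented by the difference of two chains bounding $C$, one in each $L_i$. The sphere $L_1$ lies in the ball $\{f\leq1/2\}\subset Q$. The sphere $L_2$ lies in the Lefschetz thimble of $p_1$, a disc which also contains the descending disc of $p_1$ in $Q$. Hence $A=\pm[\Sigma]$ in $H_{d+1}(P)$. The normal bundle of $Z_0$ is trivial over $U$, and $TP|_Q=TQ\otimes\C$. Therefore $\langle\mathbf c(TU),A\rangle=\pm\langle p_j(TQ),[\Sigma]\rangle\neq0$, which proves 2.

\textbf{Step 3: increasing the canonical class.} By adjunction and the Lefschetz hyperplane theorem, $K_{Z_0}=\mathcal O(N_0)$ for some $N_0$, the variety $Z_0$ is simply connected, and $H_2(Z_0)=\Z$ with $[\omega]$ the dual generator. For $l\geq1$, let $s$ be a generic small perturbation of $s_\infty^{2l}$. Its zero set $B\subset Z_0$ is smooth and misses $U$. Let $Z=\{w^2=s\}$ be the double cover branched along $B$, inside the total space of $\mathcal O(2ml)$.

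Add to the pullback of $\omega$ a small positive multiple of $i\partial\bar\partial\psi(|w|^2)$, where $\psi$ is the identity near $0$ and has small support. The result is a K\"ahler form in the same class, unchanged over $U$. Since $U$ is simply connected, it lifts to $Z$. We have $c_1(Z)=-N[\omega]$ with $N=N_0+2ml$. The ramification divisor is a copy of $B$ and is ample in $Z$. So the Lefschetz theorem identifies $\pi_1$ and $H_2$ of $Z$ with those of $B$, and hence of $Z_0$. Finally, $\chi(Z)=2\chi(Z_0)-\chi(B)$ is a polynomial of degree $n$ in $l$.
\end{proof}

\subsection{Construction of the model contact manifolds}\label{construction}

\paragraph*{The link.} By the normal form for clean intersections \cite{Po} and Weinstein's theorem, we can identify a neighbourhood of $L_1$ in $U$ with a neighbourhood of the zero section in $(T^*L_1,dq\wedge dp)$, in such a way that $L_2$ becomes the conormal bundle of $C$. Near $C$ this gives a product chart
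\begin{equation}\label{chart}
T^*S^d\times\C^r,\qquad L_1=S^d\times\R^r,\qquad L_2=S^d\times i\R^r .
\end{equation}
Since $H^1(L_2,C)=H^2(L_2,C)=0$, the form $-p\,dq$ extends to a primitive $\lambda$ of $\omega$ on $U$ whose restriction to $L_2$ is zero. Fix a function $h:L_1\to[-1,1]$ which, near $C$, is the last coordinate $q_{d+1}$ of $S^d\subset\R^{d+1}$. Let $q_\pm\in C$ be the poles, where $h=\pm1$.

Let $(M_0,\alpha_0)$ be the prequantization of $(Z,\omega)$, with Reeb period $1$. It is $2$-connected, by Proposition \ref{pair}(3). Over $U$ it is $U\times\R/\Z$, with $\alpha_0=dz+\lambda$. Thus it contains the region
$$
\mathcal U=U\times[-1/8,1/8],
$$
which does not depend on $N$. For small $\epsilon>0$, consider the disjoint Legendrian spheres
$$
\Lambda_1=\{p=\epsilon\,dh,\ z=\epsilon h\},\qquad\Lambda_2=L_2\times\{0\}.
$$
Their projections to $U$ are embedded and meet transversely in the two points $q_\pm$. So the link has exactly two Reeb chords inside $\mathcal U$. One goes from $\Lambda_2$ to $\Lambda_1$ over $q_+$, and the other goes from $\Lambda_1$ to $\Lambda_2$ over $q_-$.

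\paragraph*{The surgery.} We use a mechanical model of contact $(+1)$-surgery. Let $(x,y)\in\R^{n+1}\times\R^{n+1}$, with symplectic form $dy\wedge dx$. By the strict neighbourhood theorem \cite[Theorem 6.2.2]{Ge}, there are disjoint neighbourhoods $\mathcal N_i\subset\operatorname{int}\mathcal U$ of the $\Lambda_i$ and identifications
$$
(\mathcal N_i,\alpha_0)\cong(\{|y|=1,\ |x|\leq\rho_0\},\ y\cdot dx),\qquad\Lambda_i=\{x=0\}.
$$
The Reeb flow there is the motion of a free particle. Fix a unit vector $e$. We parametrize each $\Lambda_i$ so that its incoming chord ends at $y=e$ and its outgoing chord starts at $y=-e$.

Fix a smooth radial function $V_1$ on $\R^{n+1}$ which equals $2$ at the origin, has negative radial derivative for $0<|x|<1$, and vanishes for $|x|\geq1$. For $0<\rho<\rho_0/2$, put $V(x)=V_1(x/\rho)$. We define $M$ by replacing each $\mathcal N_i$ with the hypersurface
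$$
\{|y|^2+V(x)=1,\ |x|\leq\rho_0\}.
$$
We call the two regions $\{|x|\leq\rho\}$ of $M$ the \emph{scatterers}. The characteristic foliation of the hypersurface is spanned by the vector field $\Xi$ given by
$$
\dot x=y,\qquad\dot y=-\tfrac12\nabla V .
$$
Let $\kappa$ be a function which equals $1$ on $[0,1]$ and is supported in $[0,2)$. Let $\eta>0$ satisfy $\eta\sup|s\kappa'(s)|<1$. On the hypersurface, put
$$
\alpha=y\cdot dx+\eta\,d\big(\kappa(|x|/\rho)\,x\cdot y\big).
$$
For $|x|\leq\rho$ we have $\alpha(\Xi)=(1+\eta)|y|^2-\frac\eta2x\cdot\nabla V>0$. For $|x|\geq\rho$ we have $\alpha(\Xi)>0$ by the choice of $\eta$, taking $\kappa\geq0$. So $\alpha$ is a contact form whose Reeb field is a positive multiple of $\Xi$. It extends by $\alpha_0$ to all of $M$. We set $\xi=\ker\alpha$.

Topologically, $M$ is obtained from $M_0$ by surgery on two $n$-spheres, so it is $2$-connected. Let $\mathcal V\subset M$ be the result of the surgery on $\mathcal U$. The parameters will be chosen in the order $\epsilon,\rho,N$. It is essential that $(\mathcal V,\alpha)$ does not depend on $N$.

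\subsection{The trapped orbit}\label{trapped}

An oriented line in $\R^{n+1}$ is described by its direction $v\in S^n$ and its point $b\perp v$ closest to the origin. These are coordinates on the space of Reeb trajectories near $\Lambda_i$, in which $\Lambda_i=\{b=0\}$. Inside a scatterer, $\frac{d}{dt}(x\cdot y)=|y|^2-\frac12x\cdot\nabla V$ has a positive lower bound. So a trajectory that enters along a line $(v,b)$, with $|b|\leq\rho$, leaves along some line $(v',b')$. We claim that
\begin{equation}\label{scatter}
|b'|=|b|,\qquad|v+v'|\geq2|b|/\rho .
\end{equation}

The first identity is conservation of angular momentum. If $b=0$ then $v'=-v$. Otherwise the motion is planar, and $v'$ is obtained by rotating $v$ through $\pi-\Phi$, where $\Phi$ is the total polar angle swept out by $x$. Thus $|v+v'|=2\sin(\Phi/2)$. The two straight rays outside the scatterer contribute $2\arcsin(|b|/\rho)$ to $\Phi$. On the other hand, let $s_0$ be the minimum of $|x|$ on the trajectory. Then $V(s)\leq V(s_0)=1-|b|^2/s_0^2$ for $s\geq s_0$, so
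$$
\Phi=2\int_{s_0}^\infty\frac{|b|\,ds}{s^2\sqrt{1-V(s)-|b|^2/s^2}}\leq2\int_{s_0}^\infty\frac{ds}{s^2\sqrt{s_0^{-2}-s^{-2}}}=\pi .
$$
This proves (\ref{scatter}).

Let $\gamma_0$ be the closed orbit which follows the two chords and bounces head-on off each scatterer.

\begin{lemma}\label{unique}
For small $\rho$, the orbit $\gamma_0$ is hyperbolic, and it is the only orbit that stays in $\mathcal V$ for all positive and negative time.
\end{lemma}

\begin{proof}
Outside the scatterers, the coordinate $z$ increases at a definite rate. So an orbit that stays in $\mathcal V$ meets the scatterers infinitely often in both time directions. As $\rho\to0$, the segments between consecutive visits converge to chords of the link inside $\mathcal U$. So for small $\rho$ the orbit visits the two scatterers alternately, and its incoming and outgoing lines $(v_k,b_k)$, $(v_k',b_k')$, $k\in\Z$, are close to $(e,0)$ and $(-e,0)$ respectively.

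The transition $(v_k',b_k')\mapsto(v_{k+1},b_{k+1})$ is one of two fixed local diffeomorphisms, independent of $\rho$. Each takes $(-e,0)$ to $(e,0)$, and takes $\{b'=0\}$ to a submanifold transverse to $\{b=0\}$. So there is a constant $K$, independent of $\rho$, with
$$
|v_k'+e|+|v_{k+1}-e|\leq K(|b_k'|+|b_{k+1}|).
$$
Together with (\ref{scatter}), this gives
$$
2|b_k|/\rho\leq|v_k-e|+|v_k'+e|\leq4K\sup_i|b_i| .
$$
If $\rho<1/(2K)$, it follows that $b_k=0$ and $v_k=e$ for all $k$. So the orbit is $\gamma_0$.

Differentiating these relations at $\gamma_0$ gives the same relations for the linearized flow. Hence the linearized flow has no non-zero solution which is bounded in both time directions, and $\gamma_0$ is hyperbolic.
\end{proof}

\subsection{Index computations}\label{indices}

Fix a compatible complex structure on $TU$ and a trivialization of $\det_\C TU$, and pull them back to $\mathcal U$. Extend them over the surgered parts of $\mathcal V$. This is possible because each scatterer is $S^n\times D^{n+1}$, which has no second cohomology relative to its boundary. These choices are independent of $N$.

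\begin{lemma}\label{CZ}
For small $\rho$ we have $\mu_{CZ}(\gamma_0^k)=k(d+2-n)$.
\end{lemma}

\begin{proof}
Choose gradings of the spheres $\Lambda_1,\Lambda_2$. We first describe one bounce.

\emph{Claim.} Let $\ell$ range over a compact set of graded Lagrangians transverse to $T_e\Lambda_i$. If $\ell$ enters the scatterer along $\gamma_0$, then it leaves as a graded Lagrangian which converges, as $\rho\to0$, to
$$
T_{-e}\Lambda_i\,[\,\iota(T_e\Lambda_i,\ell)+1\,].
$$

Identify $\R^{2n+2}$ with $\C^{n+1}$ through $y+ix$. The set $\mathcal N_i$, its surgered version and their common outer part are all connected and simply connected. So on them we may measure the grading of $\ell$ by the phase of $\ell\oplus\R\Xi\subset\C^{n+1}$. Before the surgery, $T_y\Lambda_i\oplus\R\Xi=y^\perp\oplus i\R y$ has constant squared phase. So $T_e\Lambda_i$ and $T_{-e}\Lambda_i$ have the same grading.

During the bounce, $\Xi$ stays in the line $\C e$. It moves from $ie$ to $-ie$ through the negative real direction, that is, it turns through $+\pi$. This contributes $+1$. In the complementary space $e^\perp\otimes\C$, the linearized flow is
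$$
\delta\dot x=\delta y,\qquad\delta\dot y=-\frac{V'(|x|)}{2|x|}\,\delta x,
$$
where the coefficient of $\delta x$ is non-negative. Up to an error $O(\rho)$, the tangent space of $\Lambda_i$ is $\{\delta x=0\}$ at both ends. By scaling, the solution at time $\rho s$ after entry is
$$
\delta x=a_1(s)\,\delta x_0+\rho\,a_2(s)\,\delta y_0,\qquad\delta y=\rho^{-1}a_1'(s)\,\delta x_0+a_2'(s)\,\delta y_0 .
$$
Here $a_1,a_2$ are scalar functions independent of $\rho$, with $a_1\geq1$ throughout and $a_1'>0$ at the exit. Write $\ell=\{\delta y=S\,\delta x\}$ with $S$ symmetric and bounded. For small $\rho$, the transported subspace stays transverse to $\{\delta x=0\}$. At the exit it is $\{\delta y=S'\delta x\}$, with $S'=\rho^{-1}(a_1'/a_1)\,\mathrm{Id}+O(1)$. So the angles $\vartheta_a$ in (\ref{iota}) stay in $(0,\pi)$ and end close to $0$. This proves the claim.

Now take a small closed ball of Lagrangians around $T_{-e}\Lambda_1$, at the exit of the first scatterer. By the claim and the transversality of the two chords, the return map sends this ball into itself when $\rho$ is small. By Brouwer's theorem it fixes some $\ell$. It shifts the grading of $\ell$ by
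$$
\widehat\mu(\gamma_0)=\iota(T\Lambda_2,T\Lambda_1)|_{q_-}+\iota(T\Lambda_1,T\Lambda_2)|_{q_+}+2,
$$
where the two terms $\iota$ are computed from the projections to $U$.

This sum does not depend on the chosen gradings. In the chart (\ref{chart}) we may take $\theta(TL_2)=\theta(TL_1)+r/2$ along $C$. Put $\vartheta_0=\arctan\epsilon$. At $q_\pm$, the space $T\Lambda_1$ is obtained from $TL_1$ by rotating the first $d$ coordinates through $\mp\vartheta_0$. In both terms, the angles in (\ref{iota}) are $\vartheta_0$, taken $d$ times, and $\pi/2$, taken $r$ times. Hence
\begin{align*}
\iota(T\Lambda_1,T\Lambda_2)|_{q_+}&=\Big(\frac r2+\frac{d\vartheta_0}\pi\Big)-\Big(\frac{d\vartheta_0}\pi+\frac r2\Big)=0,\\
\iota(T\Lambda_2,T\Lambda_1)|_{q_-}&=\Big(\frac{d\vartheta_0}\pi-\frac r2\Big)-\Big(\frac{d\vartheta_0}\pi+\frac r2\Big)=-r .
\end{align*}
So $\widehat\mu(\gamma_0)=2-r=d+2-n$. As $\gamma_0$ is hyperbolic, the lemma follows.
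\end{proof}

\begin{prop}\label{dynamics}
Fix $\epsilon$, and fix $\rho$ as in the two lemmas above. For all large $N$, every nondegenerate contact form for $\xi$ which is sufficiently $C^\infty$-close to $\alpha$ satisfies Theorem \ref{precise}(1).
\end{prop}

\begin{proof}
\textbf{Inside $\mathcal V$.} Since $\widehat\mu(\gamma_0)<0$, there are $T_0>0$ and a neighbourhood of $\gamma_0$ such that each segment of duration $T_0$ starting in this neighbourhood has $\Delta\leq-1$. By Lemma \ref{unique} and compactness, there is $T_1$ such that a point lies in this neighbourhood whenever its orbit stays in $\mathcal V$ during $[-T_1,T_1]$. By subadditivity, there are constants $K,c>0$ such that
\begin{equation}\label{inside}
\Delta(\sigma)\leq K-cT\quad\text{for every segment $\sigma\subset\mathcal V$ of duration $T$.}
\end{equation}
These constants do not depend on $N$. We take $N$ so large that $K-2N\leq-3n$.

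\textbf{Outside $\mathcal V$.} Extend the complex structure from $U$ to $Z$ and pull it back to $M_0$. Since $M_0$ is $2$-connected and $\mathcal U$ is simply connected, our trivialization extends over $M_0$. This gives the required data on $M$. The linearized Reeb flow of $\alpha_0$ is the identity on the pullback of $TZ$, and $c_1(Z)=-N[\omega]$. So a full fiber of $M_0$ changes the grading of every Lagrangian by $-2N$. The part of a fiber which lies in $\mathcal U$ does not change it. Therefore each excursion from the top of $\mathcal V$ back to the bottom of $\mathcal V$ has $\Delta=-2N$.

A closed orbit of $\alpha$ which is not an iterate of $\gamma_0$ is either a multiple of a fiber outside $\mathcal V$, or alternates between segments in $\mathcal V$ and such excursions. In both cases
\begin{equation}\label{others}
\widehat\mu\leq K-2N\leq-3n .
\end{equation}
The same decomposition shows that an estimate of the form (\ref{inside}), with other constants, holds for all orbit segments in $M$.

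\textbf{Perturbation.} Choose $T_2$ such that every segment of duration $T_2$ has $\Delta\leq-2$. For forms $\alpha'$ close to $\alpha$, such segments have $\Delta\leq-1$, and shorter segments have uniformly bounded $\Delta$. So there is $T_3$, independent of $\alpha'$, such that closed $\alpha'$-orbits of period at least $T_3$ have $\widehat\mu\leq-2n$.

If $\alpha'$ is close enough to $\alpha$, each closed $\alpha'$-orbit of period at most $T_3$ is close to a closed $\alpha$-orbit. If the latter is $\gamma_0^k$, then by nondegeneracy the former is the $k$-th iterate of the continuation of $\gamma_0$. This continuation is hyperbolic and has the same index. Otherwise $\widehat\mu\leq-2n$, by (\ref{others}) and continuity. So all orbits other than the iterates of the continuation of $\gamma_0$ have $\mu_{CZ}\leq-n$.
\end{proof}

\section{Non-fillability of the models}\label{nonfill}

\begin{prop}\label{nofilling}
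There is $\epsilon_0>0$, depending only on the data chosen on $U$, such that for $\epsilon<\epsilon_0$ and all $\rho$ and $N$, the manifold $(M,\xi)$ has no strong filling.
\end{prop}

Throughout this section we suppose that $X$ is a strong filling of $M$. After rescaling and adding a collar, we may assume that its symplectic form restricts to $d\alpha$ on $M$.

\subsection{From a filling to a pair of Lagrangian spheres}

Consider the half-symplectization $([1,\infty)\times M_0,d(t\alpha_0))$. The map $(t,x,y)\mapsto(x,ty)$ identifies $[1,\infty)\times\mathcal N_i$ with $\{|y|\geq1,\ |x|\leq\rho_0\}$. Enlarge each of these two regions to $\{|y|^2+V\geq1,\ |x|\leq\rho_0\}$. The result is a symplectic manifold with concave boundary $M$, on which the symplectic form restricts to $d\alpha$. We glue it to $X$. The resulting manifold contains two disjoint Lagrangian copies $\{x=0\}$ of $\R^{n+1}$, which we call $D_1$ and $D_2$. They meet $[1,\infty)\times M_0$ in $[1,\infty)\times\Lambda_i$.

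Over the neighbourhood of $L_1$ in $U$, put $\tilde p=tp$. The symplectic form becomes $dq\wedge d\tilde p+dt\wedge dz$, so we are in an open subset of $T^*(L_1\times[1,\infty))$. Here $D_1$ is the graph of $\epsilon\,d(th)$, and $D_2$ is the conormal bundle of $C\times[1,\infty)$.

We now move $D_1$ so as to undo the clasp. For a small $\tau>0$, to be fixed below, put
$$
g(t)=-(t-4)^3-\tau(t-4)^2 .
$$
Choose a smooth function $\varphi(s,t)$ on $[-1,1]\times[1,\infty)$, with $\partial_s\varphi>0$, such that:
\begin{itemize}
\item[(i)] $\varphi=ts$ for $t\leq2$, and $\varphi=t(s-2)$ for $t\geq6$;
\item[(ii)] $\varphi=4s+g(t)$ if $|t-4|\leq\tau/10$, and also if $s\leq0$ and $|t-4|\leq1/2$;
\item[(iii)] the only critical point of $\varphi(1,\cdot)$ is $t=4$, and the only critical points of $\varphi(-1,\cdot)$ are $t=4$ and $t=4-2\tau/3$.
\end{itemize}
Such a function exists. First choose $\varphi(1,\cdot)$ to rise from $2$ at $t=2$ to $4$ at $t=4$ and then to fall. Choose $\varphi(-1,\cdot)$ below it, falling outside $[4-2\tau/3,4]$. Then interpolate in $s$, using that $\partial_s\varphi>0$ is a convex condition.

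Let $F(q,t)=\varphi(h(q),t)$, and replace $D_1$, over $t\geq1$, by the graph of $\epsilon\,dF$. We will take $\epsilon$ small compared with $\tau$, so that this graph stays in the chart. For $t\geq6$ the two Lagrangians are again cones over disjoint Legendrian spheres. Truncate at $t=7$, and attach Weinstein handles along these two spheres. Then close up the result with a symplectic cap, which exists for every closed contact manifold \cite{CE}.

We obtain a closed symplectic manifold $\overline X$ with two Lagrangian submanifolds $S_1,S_2$. Each is the union of a disc and the core of a handle, so it is a homotopy $(n+1)$-sphere. Their intersection points are the critical points of $F$ on $C\times[1,7]$, and they are transverse. There are three of them:
$$
\pa=(q_+,4),\qquad\pb=(q_-,4),\qquad\pc=(q_-,4-2\tau/3).
$$
Their Morse indices are $d+1$, $1$ and $0$. In particular, $\pa$ and $\pc$ have the same parity, and $\pb$ has the opposite one. We put
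$$
E_1=\epsilon\big(F(\pa)-F(\pb)\big)=8\epsilon,\qquad E_2=\epsilon\big(F(\pb)-F(\pc)\big)=4\epsilon\tau^3/27 .
$$

\subsection{Strips of small area lie in a chart}

Near $C\times[3,5]$, the chart (\ref{chart}) and the coordinate $w=t+iz$ identify $\overline X$ with an open subset of $T^*S^d\times\C^r\times\C$. There $S_2=S^d\times i\R^r\times\beta_2$, with $\beta_2=\{z=0\}$. Wherever (ii) applies, we also have
$$
S_1=\Gamma\times\R^r\times\beta_1,\qquad\Gamma=\text{graph of }4\epsilon\,dq_{d+1},\qquad\beta_1=\{z=\epsilon g'(t)\}.
$$
We identify $T^*S^d$ symplectically with the quadric $\{\sum\zeta_k^2=1\}\subset\C^{d+1}$, through
$$
\zeta\mapsto\big(\operatorname{Re}\zeta/|\operatorname{Re}\zeta|,\ |\operatorname{Re}\zeta|\operatorname{Im}\zeta\big).
$$
This gives the chart a product complex structure. Extend it to a compatible almost complex structure $J$ on $\mathcal K=[1,7]\times\mathcal U$, independent of all parameters, and then arbitrarily to $\overline X$.

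A \emph{stable strip} is a possibly broken $J$-holomorphic strip with boundary on $S_1$ and $S_2$, possibly with disc and sphere bubbles. By Stokes' theorem, we can fix the convention for the two boundary components so that a strip in the chart from $\mathsf x$ to $\mathsf y$ has area $\epsilon(F(\mathsf x)-F(\mathsf y))$.

We use the monotonicity lemma \cite[\S\S4.3, 4.7]{Si} in the following form. There is $c_0>0$ with this property: if a ball of sufficiently small radius $\varrho$, lying in a fixed compact part of the interior of $\mathcal K$, meets at most one of $S_1,S_2$ and is centered on a stable strip, then the strip has area at least $c_0\varrho^2$ in that ball. As $\epsilon\to0$ with $\tau$ fixed, $S_1\cap\mathcal K$ converges smoothly to $[1,7]\times L_1\times\{0\}$. So $c_0$, and the bound on $\varrho$, are independent of $X$, $N$, $\rho$ and $\tau$, provided $\epsilon$ is small compared with $\tau$.

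\begin{lemma}\label{bigon}
If $\tau$ is small, and then $\epsilon$ is small, there is exactly one stable strip from $\pb$ to $\pc$ of area at most $E_2$. It is a smooth regular strip of index $1$ and area $E_2$.
\end{lemma}

\begin{proof}
Fix $\varrho_0$, independent of $\tau$ and $\epsilon$, such that the ball of radius $3\varrho_0$ about $\pb$ lies in the part of the chart where $q_{d+1}\leq0$ and $|t-4|\leq1/2$. There $F=4q_{d+1}+g(t)$. At distance between $\varrho_0/2$ and $3\varrho_0$ from $(q_-,4)$, the differential of this function is bounded away from zero, uniformly for small $\tau$. So there is $\kappa_0>0$, independent of $\tau$ and $\epsilon$, such that any ball of radius $\kappa_0\epsilon$, centered at distance between $\varrho_0$ and $2\varrho_0$ from $\pb$, meets at most one of $S_1,S_2$.

A stable strip that starts at $\pb$ and reaches distance $2\varrho_0$ passes through the centers of at least $\varrho_0/(2\kappa_0\epsilon)$ disjoint balls of this kind. So its area is at least $c_0\kappa_0\varrho_0\epsilon/2$. We fix $\tau$ so small that this exceeds $E_2$.

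Our strip therefore stays where $J$, $S_1$ and $S_2$ are products. Its projections to the first two factors have exact boundary conditions and equal endpoints. They have zero area, so they are constant. Its projection to $\C$ must then be the embedded bigon between $\beta_1$ and $\beta_2$. This bigon is regular of index $1$, and constant strips at transverse intersection points are regular of index $0$.
\end{proof}

\begin{lemma}\label{family}
For this $\tau$ and small $\epsilon$, all stable strips from $\pa$ to $\pb$ of area at most $E_1$ are smooth regular strips of index $d$ and area $E_1$. They lie in $T^*S^d\times\{0\}\times\{4\}$ and form a sphere $S^{d-1}$. They sweep out a $(d+1)$-chain $\mathcal C$ whose boundary is $\pm([\Gamma]-[S^d])$.
\end{lemma}

\begin{proof}
Let $u$ be such a stable strip.

\textbf{Step 1: $u$ lies in the slice $w=4$.} For a small fixed $\delta>0$, consider the box
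$$
\mathcal B=\{|\tilde p|<\delta\}\times\{|\cdot|<\delta\}\times\mathcal R\subset T^*S^d\times\C^r\times\C,
$$
where $\mathcal R=\{|t-4|<\tau/10,\ |z|<\delta\}$. Its \emph{lateral boundary} is the part of $\partial\mathcal B$ where one of the three inequalities involving $\delta$ becomes an equality. Let $\mathcal L$ be the union of the lateral boundary and the closure of $(S_2\cap\{|t-4|<\tau/10\})\setminus\mathcal B$. This compact set is disjoint from $C\times[1,7]$. So for small $\epsilon$, balls of a fixed radius centered on $\mathcal L$ meet at most one of $S_1,S_2$. Since $E_1=8\epsilon$, monotonicity shows that $u$ avoids $\mathcal L$ when $\epsilon$ is small.

Add the ends and the breaking points to the domain of $u$, so that it is compact and connected. Then $w\circ u$ is a proper map from $u^{-1}(\mathcal B)$ to $\mathcal R$. It is holomorphic, and it takes boundary points to $\beta_1\cup\beta_2$. These two curves cross only at $w=4$, and they cut $\mathcal R$ into four regions: top, bottom, left and right. The number of preimages of a generic point is constant on each region. It is zero on the top and bottom regions, because $u$ avoids the lateral boundary.

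When we cross $\beta_2$ at a generic point $t_0\neq4$, this number changes by the algebraic number of times that the $S_2$-boundary of $u$ crosses the hypersurface $\{t=t_0\}$ of $S_2$. Indeed, all these crossings take place in $\mathcal B$. This hypersurface separates $S_2$, and $\pa$ and $\pb$ lie on the same side of it. So the change is zero, and the left and right regions are not covered either. By the open mapping theorem, $w\circ u$ is locally constant. The set of points of $u^{-1}(\mathcal B)$ where $w\circ u=4$ is therefore open and closed in the domain, and it is non-empty. So it is the whole domain.

As in Lemma \ref{bigon}, the $\C^r$-component of $u$ is constant. So $u$ is a stable strip in $T^*S^d$, with boundary on $S^d$ and $\Gamma$. By exactness it has no bubbles. It is unbroken, since every non-constant strip there goes from $q_+$ to $q_-$.

\textbf{Step 2: the strips in the quadric.} Write $\zeta=(\zeta',\zeta_{d+1})$ and $q=(q',s)$. The point of $\Gamma$ over $q$ is
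$$
\zeta'=(k-4i\epsilon s/k)\,q',\qquad\zeta_{d+1}=ks+4i\epsilon(1-s^2)/k,
$$
where $k=k(s)>0$ solves $k^2-16\epsilon^2(1-s^2)/k^2=1$. So $\zeta_{d+1}$ maps $\Gamma$ onto an analytic arc from $-1$ to $1$ in the upper half-plane, and it maps $S^d$ onto $[-1,1]$. These two arcs bound a bigon $\Omega$, whose corners have an angle $\vartheta\in(0,\pi)$. Over each point of either arc, the fiber of the corresponding Lagrangian is
$$
\{\zeta'\in(1-\zeta_{d+1}^2)^{1/2}\,S^{d-1}\}.
$$

By the argument principle, $\zeta_{d+1}\circ u$ is the Riemann map from $\R\times[0,1]$ onto $\Omega$, which is unique up to translation. Write $\sigma$ for the $\R$-coordinate on the strip. The functions $|1-\zeta_{d+1}^2|$ and $|\partial_\sigma\zeta_{d+1}|$ decay like $e^{-(\vartheta+o(1))|\sigma|}$ along $u$. We use the following fact, which follows from Schwarz reflection: a holomorphic function on $\R\times[0,1]$ which is real on the boundary and is $O(e^{a|\sigma|})$, for some $a<\pi$, is constant. It applies to the components of
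$$
\nu=\zeta'/(1-\zeta_{d+1}^2)^{1/2}.
$$
So $\nu$ is a constant in $S^{d-1}$. Conversely, every such constant defines a strip, and this strip lies in $\mathcal B$ for small $\epsilon$. These strips sweep out the image of $S^{d-1}\times\overline\Omega$, whose boundary covers $\Gamma$ and $S^d$ once each.

\textbf{Step 3: regularity.} The index is the difference $d$ of the Morse indices. Let $(\delta\zeta',\delta\zeta_{d+1})$ be in the kernel of the linearized operator on the quadric. The same fact shows that $\delta\zeta_{d+1}/\partial_\sigma\zeta_{d+1}$ is a real constant. After subtracting a multiple of $\partial_\sigma u$, we have $\delta\zeta_{d+1}=0$. Then $\delta\zeta'/(1-\zeta_{d+1}^2)^{1/2}$ is a real constant vector orthogonal to $\nu$. So the kernel has dimension at most $d$, and the operator is surjective. In the other two factors, $u$ is constant at a transverse intersection point.
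\end{proof}

The smallness conditions on $\epsilon$ in these two lemmas involve only $\mathcal K$, $J|_{\mathcal K}$ and $F$. They define the number $\epsilon_0$ in Proposition \ref{nofilling}.

\subsection{Deforming the Floer operator by a Chern class}

Let $\Lambda_{\mathrm{nov}}$ be the ring of series $\sum a_k\sT^{e_k}$, with $a_k\in\Q$ and $0\leq e_k\to\infty$. It is an integral domain. We recall what we need from \cite[\S\S3.7, 3.8]{FOOO}, with gradings reduced modulo $2$. The relevant statements there are Proposition 3.7.17, Theorem 3.8.32, the obstruction theory of Theorems 3.8.41 and 3.8.50, and the construction leading to Definition 3.8.61. There is a summary in \cite[\S2]{FOOO2}.

\begin{thm}[Fukaya--Oh--Ohta--Ono]\label{fooo}
Let $S_1,S_2$ be transverse, closed, connected, oriented and spin Lagrangian submanifolds of a closed symplectic manifold with a compatible almost complex structure. Let $\mathfrak b=\sum\sT^{e_k}Y_k$, where $0<e_k\to\infty$ and the $Y_k$ lie in a finite-dimensional space of rational smooth singular cycles of even codimension.
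\begin{enumerate}
\item[(a)] Virtual counts of stable discs, with interior marked points constrained to $\mathfrak b$, define a curved filtered $A_\infty$-structure on the cochains of $S_i$. A \emph{weak bounding cochain} is an odd cochain $b_i$, involving only positive powers of $\sT$, for which the deformed curvature is a multiple of the unit. This equation can be treated by induction over a discrete set of exponents. If it holds below the order $\sT^E$, then the obstruction to solving it at that order, by adding a term of order $\sT^E$ to $b_i$, is a class in $H^{\mathrm{even}}(S_i;\Q)/H^0(S_i;\Q)$. Adding $\sT^EY$ to $\mathfrak b$ does not affect the lower orders. It changes this class by the restriction of the Poincar\'e dual of $Y$, up to sign.
\item[(b)] Given weak bounding cochains $b_1,b_2$ for the same $\mathfrak b$, there is an odd operator $\mathfrak d$ on the free $\Lambda_{\mathrm{nov}}$-module generated by $S_1\cap S_2$, such that $\mathfrak d^2$ is a scalar multiple of the identity. The coefficient $\langle\mathfrak d\mathsf x,\mathsf y\rangle$ is the sum of the virtual counts of rigid stable strips from $\mathsf x$ to $\mathsf y$, weighted by $\sT^{\mathrm{area}}$, with any number of interior marked points constrained to $\mathfrak b$ and of boundary marked points constrained to $b_1,b_2$.
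\item[(c)] A virtual count is zero if the compactified, constrained moduli space is empty. It is the ordinary signed count if that space consists of smooth curves and is transversely cut out.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Proposition \ref{nofilling}]
\textbf{The cycle.} The union $S_1\cup S_2$ is homotopy equivalent to a wedge of two $(n+1)$-spheres and two circles. So $H^{d+1}(S_1\cup S_2;\Q)=0$, and $\mathbf c(T\overline X)$ is Poincar\'e dual to a rational cycle $Y$ disjoint from $S_1\cup S_2$. We take $Y$ transverse to the chain $\mathcal C$ of Lemma \ref{family}.

The slices $S_i\cap\{t=4\}$ are $n$-spheres. So we can close up $\mathcal C$ to a cycle in $\{4\}\times\mathcal U$ by adding chains in these slices. Shrinking $\epsilon$ to $0$ shows that the projection of this cycle to $U$ represents $\pm A$. On $\mathcal K$, the bundle $T\overline X$ is the sum of the pullback of $TU$ and a trivial line. Hence, by Proposition \ref{pair}(2),
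\begin{equation}\label{number}
\mathcal C\cdot Y=\pm\langle\mathbf c(TU),A\rangle\neq0 .
\end{equation}

By Gromov compactness, there is a positive lower bound $E_0$ for the areas of non-constant $J$-holomorphic spheres, and of non-constant discs on $S_1$ or $S_2$. For the same reason, we can choose $0<\mu<E_0$ such that no stable strip from $\pa$ to $\pb$ has area in $(E_1,E_1+\mu]$.

\textbf{The bounding cochains.} Start with $\mathfrak b=\sT^\mu Y$ and $b_1=b_2=0$. No constant disc meets $Y$, so both curvatures vanish below the order $\sT^{E_0}$. We run the induction of Theorem \ref{fooo}(a) for $S_1$ and $S_2$ simultaneously.

If $n+1$ is odd, the obstruction groups are zero. If $n+1$ is even, the obstructions lie in $H^{n+1}(S_1;\Q)\oplus H^{n+1}(S_2;\Q)$. In this case $S_1\cdot S_1=S_2\cdot S_2=\pm2$, and $S_1\cdot S_2$ is odd. So the intersection matrix of $S_1,S_2$ is invertible over $\Q$. At each order, we can therefore remove both obstructions by adding to $\mathfrak b$ a combination of two cycles representing $[S_1]$ and $[S_2]$. In both cases we obtain weak bounding cochains, with
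\begin{equation}\label{orders}
\mathfrak b\equiv\sT^\mu Y,\qquad b_1\equiv0,\qquad b_2\equiv0\pmod{\sT^{E_0}} .
\end{equation}

\textbf{The operator.} By Lemma \ref{bigon} and Theorem \ref{fooo}(c),
$$
\langle\mathfrak d\pb,\pc\rangle=\pm\sT^{E_2}+\text{higher order terms}.
$$
Now consider the terms of $\langle\mathfrak d\pa,\pb\rangle$ of order at most $\sT^{E_1+\mu}$. By the choice of $\mu$, they come from the strips of Lemma \ref{family}. By (\ref{orders}), they involve either no constraint, or a single interior constraint on $Y$. Without a constraint the moduli space has dimension $d-1>0$, so it does not contribute. With the constraint, the marked point cannot approach the boundary or the ends of the strip, because $Y$ misses $S_1\cup S_2$. So the constrained moduli space consists of smooth curves and is transversely cut out. Its signed count is $\pm\mathcal C\cdot Y$, since the sphere $S^{d-1}$ of strips is connected. Thus
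$$
\langle\mathfrak d\pa,\pb\rangle=\pm(\mathcal C\cdot Y)\,\sT^{E_1+\mu}+\text{higher order terms},
$$
and this is non-zero by (\ref{number}).

The operator $\mathfrak d$ is odd, and $\pb$ is the only generator whose parity differs from that of $\pa$. Therefore
$$
\langle\mathfrak d^2\pa,\pc\rangle=\langle\mathfrak d\pa,\pb\rangle\,\langle\mathfrak d\pb,\pc\rangle\neq0 .
$$
This contradicts the fact that $\mathfrak d^2$ is a scalar. So the filling $X$ does not exist.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{precise}}\label{proofs}

Choose $\epsilon<\epsilon_0$, then $\rho$ as in Lemmas \ref{unique} and \ref{CZ}, and then any $N$ which is large enough for Proposition \ref{dynamics}. Nondegenerate contact forms are $C^\infty$-dense, so that proposition gives part 1 of Theorem \ref{precise}.

For part 2, note that all Conley--Zehnder indices are negative. So by (\ref{index}), a curve with $2g+s\geq2$ has negative index. A plane asymptotic to $\gamma$ has index $n-2+\mu_{CZ}(\gamma)$. For $\gamma=\gamma_0$ this equals $d$. For $\gamma=\gamma_0^k$ with $k\geq2$, it is at most $2d+2-n\leq0$. For all other orbits it is at most $-2$.

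For part 3, since $H^2(M;\R)=0$, any weak filling of $M$ can be deformed to a strong one \cite[Proposition 6]{MNW}. Proposition \ref{nofilling} excludes this.

Finally, the Gysin sequence gives $b_k(Z)\leq b_{k-2}(Z)+b_k(M_0)$ for all $k$. Since $|\chi(Z)|\to\infty$, the total Betti number of $M_0$ is unbounded as $N\to\infty$. Two surgeries change it by a bounded amount, so we obtain infinitely many diffeomorphism types of $M$. This proves Theorem \ref{precise}.

For $d=3$, the theorem applies to every $n\geq8$. By part 2, no curve without negative ends has index $1$. As explained in the introduction, setting all $q_\gamma$ to zero is then an augmentation, and $AT(M,\xi)=\infty$. This proves Theorem \ref{main}.\qed

\end{document}
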